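\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\scs}{\operatorname{scs}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{Supersequences of Series-Parallel Orders\\
and the Optimality of List Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A partial order is \emph{series-parallel} if it can be assembled from single
elements by placing orders one after the other or side by side. We show that,
for every $\eps>0$, it is NP-hard to approximate within a factor of $2-\eps$
the minimum makespan of jobs on identical machines with series-parallel
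precedence constraints. This remains true if the precedence graph is planar and
of treewidth two. We also show that, unless $\mathrm{P}=\mathrm{NP}$, there is
no polynomial-time approximation scheme for unit jobs with series-parallel
constraints. Both results are derived from a gap theorem for common
supersequences over a fixed alphabet. Since Graham's list scheduling algorithm
of 1966 achieves the ratio~2, the first result determines the approximability
of series-parallel scheduling.
\end{abstract}

\section{Introduction}

\subsection{Supersequences of Labeled Orders}

A common supersequence of several words can be read as a program that serves
all of the words at once, one letter in each step. We consider this notion for
partially ordered sets of letters, and we use it to prove lower bounds for
scheduling. Throughout, $[q]=\{1,\ldots,q\}$, the $i$th letter of a word $x$ is
$x[i]$, and all orders are finite and nonempty.

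\begin{definition}
The \emph{parallel composition} of two orders is their disjoint union. In their
\emph{series composition}, in addition, every element of the first precedes
every element of the second. An order is \emph{series-parallel} if it can be
obtained from single elements by these two operations.
\end{definition}

Replacing an element of a series-parallel order by a series-parallel order
again gives a series-parallel order. We use this freely.

\begin{definition}
A \emph{labeled order} over $[q]$ is an order $(P,\prec)$ together with a map
$\lambda:P\to[q]$. A word $x$ over $[q]$ \emph{hosts} $P$ if there is a map
$\varphi:P\to[|x|]$ such that $\varphi(u)<\varphi(v)$ whenever $u\prec v$, and
$x[\varphi(u)]=\lambda(u)$ for all $u$. It \emph{weakly hosts} $P$ if the same
holds with $x[\varphi(u)]\ge\lambda(u)$ in place of equality. The minimum
length of a word that hosts $P$ is denoted by $\scs(P)$.
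\end{definition}

We identify a word with a labeled chain. For a parallel composition of words,
$\scs$ is then the length of a shortest common supersequence. Jiang and
Li~\cite{JL95} showed that this length is hard to approximate within any
constant if the alphabet is unbounded. Hardness of approximation over fixed
alphabets is the subject of a technical report of Bonizzoni, Duella and
Mauri~\cite{BDM94}, which we do not use. Bhatia, Khuller and Naor~\cite{BKN00}
studied the closely related loading time problem on general orders, and proved
hardness factors that grow with the size of a fixed alphabet.

We need a fixed alphabet, series-parallel orders and, for one application, a
lower bound that holds even for weak hosting. Section~\ref{sec:scs} proves such
a gap theorem with the help of the synchronization strings of Haeupler and
Shahrasbi~\cite{HS21}. The gap is then enlarged by a product construction of
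the kind used in~\cite{JL95,BKN00}.

\subsection{Scheduling with Precedence Constraints}

In the problem $P|\mathrm{prec}|C_{\max}$, jobs with given processing times are
to be run without interruption on $m$ identical machines, where $m$ is part of
the input. A partial order specifies which jobs must be complete before others
may start. The goal is to minimize the \emph{makespan}, the time at which the
last job ends. Graham~\cite{Gra66} proved that list scheduling is a
$(2-1/m)$-approximation algorithm. Lenstra and Rinnooy Kan~\cite{LR78} showed
that it is NP-hard to achieve a ratio below $4/3$. Narrowing this gap is the
first of the ten open problems of Schuurman and Woeginger~\cite{SW99}.
Svensson~\cite{Sve11} ruled out the ratio $2-\eps$, even for unit jobs, under a
strengthening of the Unique Games Conjecture due to Bansal and
Khot~\cite{BK09}. Bazzi and Norouzi-Fard~\cite{BN15} derived related bounds
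from a hypothesis on $k$-partite graphs.

Series-parallel constraints describe computations built from nested fork and
join operations, and they often make scheduling easier. For example, total
weighted completion time on one machine can be minimized in polynomial time
under such constraints~\cite{Law78}. For the makespan on parallel machines,
unit jobs can be scheduled optimally in polynomial time if the order is a
rooted tree~\cite{Hu61}. The problem becomes NP-hard for unit jobs and disjoint
unions of in-trees and out-trees~\cite{GJTY83}, and for arbitrary jobs, chains
and two machines~\cite{DLY91}; see~\cite{PB18} for a survey. These results
concern exact solutions. To our knowledge, the ratio~2 had not been improved
for series-parallel orders, and a polynomial-time approximation scheme (PTAS)
had not been excluded, even conditionally. The lower bounds
of~\cite{LR78,Sve11} do not carry over. They use unit jobs and makespans
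bounded by a constant, and series-parallel instances of this kind can be solved
exactly by dynamic programming over load vectors.

In Section~\ref{sec:sched} we prove that \emph{for every $\eps>0$, it is
NP-hard to approximate the makespan within $2-\eps$ for series-parallel orders}
(Theorem~\ref{thm:main}). The bound also holds for planar precedence graphs of
treewidth two, and for the total completion time. For arbitrary processing
times, this strengthens Svensson's theorem in two ways: the order is
series-parallel, and the only assumption is $\mathrm{P}\ne\mathrm{NP}$. For
unit jobs we do not reach the factor~2, but we exclude a PTAS
(Theorem~\ref{thm:unit}).

One step of the reduction represents the letters of an alphabet by chains of
jobs with different frequencies. Frequencies were used for job shops by Feige
and Scheideler~\cite{FS02} and by Mastrolilli and Svensson~\cite{MS11}. Das and
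Sun~\cite{DS25} used them to reduce supersequence and loading time problems to
scheduling with a shared resource, and Lemma~\ref{lem:test} is a variant of
their encoding. In their model a single job can demand the whole resource. Ours
has no such jobs, and we obtain the factor~2 by nesting many copies of the
encoding at different time scales.

\section{Supersequences of Series-Parallel Orders}
\label{sec:scs}

The aim of this section is a gap theorem for words and, as a consequence,
an arbitrarily large constant gap for series-parallel orders. We rely on two
published results. Let $\tau(\Gamma)$ be the size of a minimum vertex cover of
a graph~$\Gamma$.

\begin{fact}[see \cite{BK99}]
\label{fact:vc}
There is a constant $c_0>0$ such that, given a graph $\Gamma$ of maximum degree
three on $\nu$ vertices and an integer $k\le\nu$, it is NP-hard to distinguish
$\tau(\Gamma)\le k$ from $\tau(\Gamma)>k+c_0\nu$.
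\end{fact}

\begin{fact}[{\cite[Theorem 1.2]{CHLSW19}}, with parameter $1/4$]
\label{fact:sync}
There are a fixed alphabet and a deterministic algorithm that, given $\ell$,
computes in time polynomial in $\ell$ a word $h$ of length $\ell$ over this
alphabet with the following property. For all $1\le i<j<k\le\ell+1$, every
common subsequence of $h[i]\cdots h[j-1]$ and $h[j]\cdots h[k-1]$ has length
less than $(k-i)/8$.
\end{fact}

Fix $q_0\ge3$ so that this alphabet can be identified with
$\{2,\ldots,q_0-1\}$. A set of pairs of integers is \emph{increasing} if it can
be listed so that both coordinates strictly increase. The first half of the
next proof is the self-matching argument of~\cite{HS21}.

\begin{lemma}
\label{lem:drift}
Let $h$ be as in Fact~\ref{fact:sync}, let $I\subseteq[\ell]$ be an interval,
and let $M\subseteq I\times I$ be increasing. If $a\ne a'$ and $h[a]\le h[a']$
for all $(a,a')\in M$, then $|M|\le|I|-|I|/(2q_0)$.
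\end{lemma}

\begin{proof}
First consider the pairs of $M$ with $a<a'$ and $h[a]=h[a']$, in increasing
order. Split them into groups as follows: if $(a_1,a_1')$ is the first pair not
yet in a group, the next group consists of all remaining pairs $(a,a')$ with
$a<a_1'$. If the last pair of this group is $(a_r,a_r')$, call $[a_1,a_r']$ its
\emph{range}. The group gives a common subsequence of
$h[a_1]\cdots h[a_1'-1]$ and $h[a_1']\cdots h[a_r']$, so its size is less than
one eighth of the size of its range. If the next two groups begin with
$(b,b')$ and $(d,d')$, then $d\ge b'>a_r'$. Hence every position lies in at
most two ranges, and the groups contain at most $|I|/4$ pairs in all. By
symmetry, at most $|I|/2$ pairs of $M$ satisfy $h[a]=h[a']$.

Now let $z=|I|-|M|$. Exactly $z$ positions of $I$ do not occur as a first
coordinate in $M$, so
\[
\sum_{(a,a')\in M}\bigl(h[a']-h[a]\bigr)
\le\sum_{i\in I}h[i]-\sum_{(a,a')\in M}h[a]\le(q_0-1)z.
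\]
Thus at most $(q_0-1)z$ pairs satisfy $h[a]<h[a']$. It follows that
$|I|-z\le|I|/2+(q_0-1)z$, that is, $z\ge|I|/(2q_0)$.
\end{proof}

\begin{definition}
An \emph{expansion} of a word $y$ is a word $x=x_1x_2\cdots x_{|y|}$ in which
each $x_i$ is either the single letter $y[i]$ or an arbitrary word of length at
least two. In the first case the letter of $x_i$ is \emph{old}, and in the
second case the letters of $x_i$ are \emph{new}. The \emph{excess} of a set $I$
of positions of $y$ is $\sum_{i\in I}(|x_i|-1)$.
\end{definition}

Every supersequence of a nonempty word $y$ is an expansion of $y$. A set of
positions with excess $u$ gives rise to at most $2u$ new letters.

\begin{theorem}
\label{thm:words}
There is a constant $c>0$ for which the following problem is NP-hard. Given a
word $y$ and a nonempty set $\mathcal S$ of words, all over $[q_0]$, and an
integer $n$ with $|y|\le n\le2|y|$, distinguish between these cases.
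\begin{itemize}
\item[\rm(yes)] Some word of length at most $n$ hosts $y$ and every word in
$\mathcal S$.
\item[\rm(no)] No expansion of $y$ of length at most $(1+c)n$ weakly hosts
every word in $\mathcal S$.
\end{itemize}
\end{theorem}

The idea is to compare $h$ with a copy of $h$ that has one extra letter. Unless
room is made near that letter, the longer word falls behind, and by
Lemma~\ref{lem:drift} it cannot catch up. Making room will correspond to
putting a vertex in the cover.

\begin{proof}
We write $q$ for $q_0$. Let $(\Gamma,k)$ be as in Fact~\ref{fact:vc}, where
$\Gamma$ has vertex set $[\nu]$ and at least one edge. Color $\Gamma$ properly
with the colors $1,\ldots,4$. Put
\[
g=5q\nu,\qquad \ell=2g+16q\nu,\qquad \pi_v=g+16qv\quad(v\in[\nu]),
\]
and let $h$ be the word of length $\ell$ from Fact~\ref{fact:sync}. The word
$F=(1\,2\cdots q)^{\ell+1}$ hosts every word of length $\ell+1$. Let
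$E=|F|+\nu$ and $Z=1^E$, and define
\[
y=hZ\;FZ\;hZ\;FZ\;hZ\;FZ\;hZ .
\]
For an edge $e$ and a color $j$, define a word $s_{e,j}$ of length $\ell+1$ as
follows. If $e$ has an endpoint $v$ of color $j$, then $s_{e,j}$ is $h$ with
the letter $q$ inserted after position $\pi_v$. Otherwise $s_{e,j}$ consists of
$\ell+1$ letters $q$. The set $\mathcal S$ contains, for every edge $e$, the
word
\[
w_e=s_{e,1}Z\;s_{e,2}Z\;s_{e,3}Z\;s_{e,4}Z .
\]
Let $n=|y|+k$. Since $n=O(\nu)$, we can fix $c>0$ so that $cn\le c_0\nu$.

Suppose that $\Gamma$ has a vertex cover of size at most $k$. For each vertex
$v$ of the cover, of color $j$, insert the letter $q$ after position $\pi_v$ of
the $j$th copy of $h$ in $y$. The resulting word has length at most $n$ and
hosts $y$. To see that it hosts $w_e$, let $j$ be the color of an endpoint of
$e$ in the cover. Map $s_{e,j}Z$ into the $j$th copy of $hZ$, and map the other
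three words $s_{e,i}Z$, in order, into the three copies of $FZ$. This respects
the order, because exactly $j-1$ copies of $F$ precede the $j$th copy of $h$.

For the converse, let $x$ be an expansion of $y$ of length $|y|+t$, with
$t\le\nu$, that weakly hosts every $w_e$. We show that $\tau(\Gamma)\le t$.
This suffices: if $\tau(\Gamma)>k+c_0\nu$, an expansion of length at most
$(1+c)n$ has $t\le k+c_0\nu<\tau(\Gamma)\le\nu$. Note that $x$ has at most
$2\nu$ new letters.

\medskip\noindent\emph{Selecting an endpoint.}
Fix an edge $e$ and a map that witnesses that $x$ weakly hosts $w_e$. For
$j\le3$, let $F_j$ be the part of $x$ that arises from the $j$th copy of $F$.
It has length at most $E$. Let $j$ be the least index such that $s_{e,j}$ is
mapped entirely to the left of $F_j$, and let $j=4$ if there is no such index.
If $j>1$, the last letter of $s_{e,j-1}$ is mapped into or beyond $F_{j-1}$.
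It is followed in $w_e$ by the $E$ letters of $Z$, so $s_{e,j}$ is mapped
entirely to the right of $F_{j-1}$.

All letters of $s_{e,j}$ are at least~2, so none is mapped to an old letter of
a copy of $Z$. Each of them is therefore mapped to a new letter or to an old
letter of the $j$th copy of $h$. As $h$ does not contain $q$ and
$\ell+1>2\nu$, the word $s_{e,j}$ cannot consist of letters $q$ only. Hence $e$
has an endpoint $v$ of color $j$. We \emph{select} $v$. The selected vertices
form a vertex cover.

\medskip\noindent\emph{Finding excess near a selected vertex.}
Let $M$ consist of the pairs $(a,a')$ such that the letter of $s_{e,j}$ that
stems from position $a$ of $h$ is mapped to an old letter that stems from
position $a'$ of the $j$th copy of $h$. Then $M$ is increasing,
$|M|\ge\ell-2\nu$, and $h[a]\le h[a']$ for all $(a,a')\in M$. Call $a$
\emph{fixed} if $(a,a)\in M$.

The pairs with $a\le g$ form an initial segment of $M$, and so do the pairs
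with $a'\le g$. Both segments have at least $g-2\nu$ members, so at least
$g-2\nu$ pairs lie in $[g]\times[g]$. Since $g/(2q)>2\nu$,
Lemma~\ref{lem:drift} shows that one of the first $g$ positions is fixed.
Symmetrically, one of the last $g$ positions is fixed. We may thus let $a$ be
the largest fixed position with $a\le\pi_v$, and $b$ the smallest with
$b>\pi_v$.

Let $I=\{a+1,\ldots,b-1\}$, and let $u$ be the excess of $I$ in the $j$th copy
of $h$. Between the two fixed letters, $s_{e,j}$ has $|I|+1$ letters and $x$
has $|I|+u$. Hence $u\ge1$. In particular, $I$ is nonempty and contains $\pi_v$
or $\pi_v+1$. At most $2u$ of these letters of $x$ are new, so at least
$|I|-2u$ pairs of $M$ lie in $I\times I$. No position of $I$ is fixed, and
Lemma~\ref{lem:drift} gives $u\ge|I|/(4q)$.

\medskip\noindent\emph{Counting.}
Keep one such interval $I_v$ for every selected vertex $v$, regarded as a set
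of positions of $y$. Consider a connected component of the intersection graph
of these intervals. Suppose that it has $r$ members and union $U$. If $r=1$,
the excess of $U$ is at least~1. If $r\ge2$, then $|U|\ge16q(r-1)$ by the
spacing of the positions $\pi_v$. A minimal subfamily with union $U$ covers no
position more than twice, so the excess of $U$ is at least
$|U|/(8q)\ge2(r-1)\ge r$. Different components have disjoint unions, and the
total excess is $t$. Hence at most $t$ vertices are selected.
\end{proof}

The next lemma turns a fractional solution into a word. We use it once to
enlarge the gap and once more in Section~\ref{sec:sched}.

\begin{lemma}
\label{lem:mark}
Let $P$ be a labeled order over $[q]$. Suppose that every $u\in P$ has a real
interval $I_u=[l_u,r_u)$ such that $r_u\le l_v$ whenever $u\prec v$. Let
$f_1,\ldots,f_q$ be nonnegative step functions of bounded support with
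$\int_{I_u}f_{\lambda(u)}\ge1$ for all $u$. Then
$\scs(P)\le\sum_{a=1}^q\int f_a$.
\end{lemma}

\begin{proof}
Let $\Phi_a(z)=\int_{-\infty}^zf_a$. For every $a$ and every integer $i$ with
$1\le i\le\int f_a$, put a mark with the letter $a$ at the least $z$ with
$\Phi_a(z)=i$. If $\lambda(u)=a$, there is an integer $i$ with
$\Phi_a(l_u)<i\le\Phi_a(r_u)$, and so $(l_u,r_u]$ contains a mark with the
letter $a$. Reading the marks from left to right, with ties broken arbitrarily,
gives a word that hosts $P$.
\end{proof}

\begin{corollary}
\label{cor:gap}
For every integer $C\ge2$ there is an integer $q\ge C$ such that, given a
series-parallel labeled order $P$ over $[q]$ and a positive integer $n$ in
unary, it is NP-hard to distinguish $\scs(P)\le n$ from $\scs(P)\ge Cn$.
\end{corollary}

\begin{proof}
For labeled orders $P$ and $Q$, obtain $P\otimes Q$ by replacing each $u\in P$
by a copy of $Q$, in which the element $v$ is labeled with the pair
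$(\lambda(u),\lambda(v))$. We claim that
$\scs(P\otimes Q)=\scs(P)\scs(Q)$.

If $x$ hosts $P$ and $x'$ hosts $Q$, then replacing each letter $a$ of $x$ by
$(a,x'[1])\cdots(a,x'[|x'|])$ gives a word that hosts $P\otimes Q$. Conversely,
let $z$ host $P\otimes Q$, and identify position $i$ of $z$ with $[i-1,i)$. Let
$I_u$ be the smallest interval that contains the image of the copy of $Q$ that
replaced $u$. It contains at least $\scs(Q)$ letters with first component
$\lambda(u)$. Let $f_a$ equal $1/\scs(Q)$ on the letters with first component
$a$, and zero elsewhere. Lemma~\ref{lem:mark} gives $\scs(P)\le|z|/\scs(Q)$,
which proves the claim.

Given $(y,\mathcal S,n_0)$ as in Theorem~\ref{thm:words}, let $P_0$ be the
parallel composition of $y$ and the words in $\mathcal S$. Then
$\scs(P_0)\le n_0$ in the yes case and $\scs(P_0)>(1+c)n_0$ in the no case.
Choose a constant $r$ with $(1+c)^r\ge C$. Let $P$ be the product of $r$ copies
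of $P_0$, and let $n=n_0^r$ and $q=\max\{q_0^r,C\}$. The order $P$ is
series-parallel and has $|P_0|^r$ elements.
\end{proof}

\section{Scheduling Series-Parallel Orders}
\label{sec:sched}

We now turn the gap of Corollary~\ref{cor:gap} into a gap of almost~2 between
makespans.

\begin{definition}
Let $(J,\prec)$ be an order of \emph{jobs} with positive integer lengths $p_j$.
A \emph{timetable} gives each job $j$ a start time $S_j\ge0$ such that
$S_i+p_i\le S_j$ whenever $i\prec j$. Job $j$ \emph{runs} during
$[S_j,S_j+p_j)$. A timetable is a \emph{schedule} on $m$ machines if at most
$m$ jobs run at any time. The minimum makespan $\max_j(S_j+p_j)$ of a schedule
is denoted by $\OPT$.
\end{definition}

Rounding all start times down turns a schedule into a schedule, since all jobs
that run during $[t,t+1)$ after the rounding ran just before time $t+1$
originally. We may therefore assume that start times are integers, and we call
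the intervals $[t,t+1)$ \emph{steps}. The \emph{span} of a set of jobs is the
interval from its first start to its last completion. For a set $O$ of times,
$|O|$ is its measure.

We first describe the reduction informally. Nearly all of the work lies in a
long sequence of \emph{blocks}. A block is a set of unit jobs that fills all
but $N$ of the machines. If more than $N$ machines are otherwise occupied, a
block needs two steps instead of one. Beside the blocks runs a \emph{test}
derived from $P$. It consists of \emph{waits}, which fit on the $N$ spare
machines, and \emph{pulses}, which do not. In the yes case the pulses can be
made to coincide so well that they cover only a fraction $\eta$ of the time,
and the blocks simply pause for them. In the no case they cover a fraction of
order $C\eta$.

One test gives only a tiny gap. We therefore run $K$ layers of tests at
different time scales, with every pulse of one layer much longer than an entire
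test of the layer below. The interference caused by different layers then
accumulates. We choose $K$ so that $K\eta$ is small and $KC\eta$ is large. In
the yes case almost no time is lost, and in the no case the blocks advance at
barely more than half speed.

Let $C$, $q$, $P$ and $n$ be as in Corollary~\ref{cor:gap}, and put
\[
\Lambda=q^{q-1},\qquad \eta=\frac1{2q+1},\qquad D=(2q+1)n\Lambda,\qquad
\ell_a=q^{q-a}\quad(a\in[q]).
\]
The \emph{test} $V$ is obtained from $P$ by replacing each element with label
$a$ by a chain of jobs. The chain consists of $q^{a-1}$ repetitions of the
following three jobs: a \emph{wait} of length $q\ell_a$, a \emph{pulse} of
length $\ell_a$, and another wait of length $q\ell_a$. Whatever the label, the
chain has length $(2q+1)\Lambda$, and its pulses have total length $\Lambda$.
The \emph{pulse set} of a timetable of $V$ is the set of times at which some
pulse runs.

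\begin{lemma}
\label{lem:test}
If $\scs(P)\le n$, then $V$ has a timetable within $[0,D)$, with integer start
times, whose pulse set has measure at most $\eta D$. If $\scs(P)\ge Cn$, then
the pulse set of every timetable of $V$ has measure at least $C\eta D/2$.
\end{lemma}

\begin{proof}
Suppose that a word of length at most $n$ hosts $P$ by a map $\varphi$. Start
the chain of $u$ at time $(\varphi(u)-1)(2q+1)\Lambda$ and run it without gaps.
Chains that start together belong to elements with the same label, so their
pulses coincide. The pulse set has measure at most $n\Lambda=\eta D$.

Now consider any timetable, with pulse set $O$. Let $O_a$ be the set of times
at which a pulse with label at most $a$ runs, let $O_0=\emptyset$, and define
\[
f_a=\frac1\Lambda\Bigl(\mathbf 1_{O_a\setminus O_{a-1}}
+\frac1q\mathbf 1_O\Bigr).
\]
Then $\sum_a\int f_a=2|O|/\Lambda$. Let $u\in P$ have label $a$, and let $I_u$
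be the span of its chain. Extend the interval of each pulse of this chain by
$q\ell_a$ in both directions, and call the result the \emph{window} of the
pulse. Because of the waits, these windows are disjoint and lie in $I_u$.

The integral of $f_a$ over each window is at least $\ell_a/\Lambda$. If the
pulse is disjoint from $O_{a-1}$, this follows from the first term of $f_a$.
Otherwise the pulse meets a pulse of length at least $q\ell_a$. The window then
contains a part of $O$ of measure $q\ell_a$, and the bound follows from the
second term. Summing over the $q^{a-1}$ windows gives $\int_{I_u}f_a\ge1$. By
Lemma~\ref{lem:mark}, $\scs(P)\le2|O|/\Lambda$. If $\scs(P)\ge Cn$, then
$|O|\ge Cn\Lambda/2=C\eta D/2$.
\end{proof}

\begin{theorem}
\label{thm:main}
For every $\eps$ with $0<\eps<1$, given a series-parallel order of jobs, a
number $m$ of machines and an integer $T$, it is NP-hard to distinguish
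$\OPT\le T$ from $\OPT>(2-\eps)T$. This holds even if all numbers are written
in unary.
\end{theorem}

\begin{proof}
We reduce from the problem of Corollary~\ref{cor:gap} with
$C=\lceil128/\eps^2\rceil$. Put
\[
K=\lfloor\eps/(4\eta)\rfloor,\qquad \gamma=C\eta/8 .
\]
Since $q\ge C$, we have $\gamma<1$ and $\eps/(4\eta)\ge1$, and hence
$K\ge\eps/(8\eta)$. Therefore
\begin{equation}
\label{eq:par}
(1-\eta)^K\ge1-\frac\eps4
\qquad\text{and}\qquad
(1-\gamma)^K\le\frac1{\gamma K}\le\frac{64}{C\eps}\le\frac\eps2 .
\end{equation}

\medskip\noindent\emph{The instance.}
Let $R=8(1-\eta)D=16qn\Lambda$. For $i=0,\ldots,K$, let
\[
T_i=(8D)^i,\qquad H_i=R^i=(1-\eta)^iT_i .
\]
The construction uses three integers $N$, $W$ and $m$, specified below. Let
$V_i$ be obtained from $V$ by multiplying all lengths by $8T_{i-1}$ and then
replacing each pulse by $W$ pairwise incomparable \emph{pulse jobs} of the same
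length. Each wait remains a single job. Define orders $J_0,\ldots,J_K$ as
follows.
\begin{itemize}
\item $J_0$ is a \emph{block}: a set of $m-N$ pairwise incomparable unit jobs.
\item For $i\ge1$, $J_i$ is the parallel composition of $V_i$ with the series
composition of $R$ copies of $J_{i-1}$. These copies are the \emph{children} of
$J_i$.
\end{itemize}
Each $J_i$ is series-parallel. It contains $H_i$ blocks, and of any two of
them, one entirely precedes the other. Let $N$ be the total number of waits in
$J_K$, which does not depend on $W$ or $m$, and set
\[
W=2NT_K+1,\qquad m=N+NW,\qquad T=T_K .
\]
The instance is $J_K$ on $m$ machines. There are $N/2$ pulses in all, so there
are fewer than $m-N$ pulse jobs. As $q$ and $K$ depend only on $\eps$, the
number of jobs and all numbers in the instance are polynomial in $|P|+n$.

\medskip\noindent\emph{The case $\scs(P)\le n$.}
We show by induction that $J_i$ has a timetable within $[0,T_i)$ in which no
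pulse job runs at the same time as a job of a block. This is clear for $i=0$.
For $i\ge1$, scale the timetable of Lemma~\ref{lem:test} by $8T_{i-1}$ and use
it for $V_i$, starting the $W$ jobs of each pulse together. Divide $[0,T_i)$
into $D$ cells of length $8T_{i-1}$. In at least $(1-\eta)D$ cells no pulse job
of $V_i$ runs. Each such cell accommodates eight children, one after the other,
so all $R$ children can be placed in order. This completes the induction.

At any time, the resulting timetable of $J_K$ runs at most $N$ waits, together
with either pulse jobs or the jobs of one block. It is thus a schedule on $m$
machines, and $\OPT\le T$.

\medskip\noindent\emph{The case $\scs(P)\ge Cn$.}
Consider a schedule with integer start times. We may assume that its makespan
is at most $2T_K$. By the choice of $W$, every pulse then has $N+1$ jobs with a
common start time. Choose such jobs, and call the interval during which they run
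the \emph{core} of the pulse. Within a core, at most $m-N-1$ jobs of a block
can run in any one step. For every copy of $V_i$, the waits and the cores form a
timetable of $V$, scaled by $8T_{i-1}$.

Let $\rho_i=2-(1-\gamma)^i$. We claim that the span of every copy of $J_i$ has
length at least $\rho_iH_i$. This is clear for $i=0$. Consider a copy of $J_i$
with $i\ge1$. Let $I$ be its span, and let $O\subseteq I$ be the union of the
cores of its test $V_i$. By Lemma~\ref{lem:test},
\[
|O|\ge8T_{i-1}\cdot C\eta D/2=4\gamma T_i .
\]
Every maximal interval of $O$ has length at least $8T_{i-1}$. Remove a piece of
length $2T_{i-1}$ from both ends of each of them, and call the remaining set
$O'$. Then $|O'|\ge|O|/2\ge2\gamma H_i$.

Call a child \emph{quick} if its span is shorter than $2H_{i-1}$, and
\emph{slow} otherwise. The span of a quick child is disjoint from $O'$. Indeed,
if it met $O'$, it would be contained in $O$, because $H_{i-1}\le T_{i-1}$.
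Each of the $H_{i-1}$ blocks of the child would then need at least two steps,
and the child would be slow.

Let $\alpha R$ be the number of slow children. The spans of the children are
pairwise disjoint. By induction, those of the quick children have total length
at least $(1-\alpha)\rho_{i-1}H_i$. The rest of $I$ contains $O'$, and it also
contains the spans of the slow children, whose total length is at least
$2\alpha H_i$. With $\beta=\max\{\alpha,\gamma\}$, we obtain
\[
\frac{|I|}{H_i}\ge(1-\alpha)\rho_{i-1}+2\beta
\ge\rho_{i-1}+\beta(2-\rho_{i-1})
\ge\rho_{i-1}+\gamma(2-\rho_{i-1})=\rho_i .
\]
This proves the claim. By~\eqref{eq:par}, the makespan is at least
\[
\rho_KH_K=\bigl(2-(1-\gamma)^K\bigr)(1-\eta)^KT
\ge\Bigl(2-\frac\eps2\Bigr)\Bigl(1-\frac\eps4\Bigr)T>(2-\eps)T .
\qedhere
\]
\end{proof}

The graph that represents a series-parallel order may contain large complete
bipartite subgraphs. They can be avoided by making forks and joins explicit. A
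\emph{two-terminal series-parallel} digraph is either a single arc, or is
obtained from two such digraphs by identifying the sink of one with the source
of the other, or by identifying their sources and identifying their sinks.
These digraphs are planar and have treewidth at most two.

\begin{corollary}
\label{cor:tw}
For every $\eps>0$, it is NP-hard to approximate the makespan within $2-\eps$
if the precedence graph is a two-terminal series-parallel digraph.
\end{corollary}

\begin{proof}
Take an instance with a series-parallel order $J$. Represent each job $j$ by a
path $s\to j\to t$, where $s$ and $t$ are new unit jobs, and combine these
paths by the compositions that define $J$. The resulting digraph induces the
given order on $J$ and has $Y\le2|J|$ new jobs. Multiply the lengths of the
original jobs by an integer $A$. The new optimum is at least $A\cdot\OPT$.

Conversely, take an optimal schedule of $J$ with integer start times $S_j$, and
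assign its jobs to machines. Keep the assignment, and start $j$ at time
$(A+Y)S_j+Y$. Then $j$ ends by time $(A+Y)(S_j+p_j)$. For a new job $z$, let
$\theta(z)$ be the latest completion time, in the old schedule, of an original
job that precedes $z$, or zero if there is none. The function $\theta$ is
nondecreasing along directed paths, and $\theta(z)\le S_j$ if $z$ precedes $j$.
Run the new jobs with $\theta(z)=t$ one after the other, in topological order,
within $[(A+Y)t,(A+Y)t+Y)$. Some machine is idle throughout this interval: any
machine if $t=0$, and otherwise one that completed a job at time $t$ in the old
schedule. We obtain a schedule with makespan at most $(A+2Y)\OPT$.

For $A=\lceil2Y/\delta\rceil$, the new optimum therefore lies between
$A\cdot\OPT$ and $(1+\delta)A\cdot\OPT$. Since $\delta>0$ is arbitrary, the
result follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
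\label{cor:sum}
For every $\eps>0$, it is NP-hard to approximate the minimum total completion
time of a series-parallel order on identical machines within $2-\eps$.
\end{corollary}

\begin{proof}
Given $J$ and $\delta>0$, let $Q=\lceil|J|/\delta\rceil$ and
$A=\lceil Q/\delta\rceil$. Multiply all lengths by $A$, and add $Q$ unit jobs
that succeed all jobs of $J$. The minimum total completion time is at least
$QA\cdot\OPT$ and at most
$(|J|+Q)(A\cdot\OPT+Q)\le(1+\delta)^2QA\cdot\OPT$. Now apply
Theorem~\ref{thm:main}.
\end{proof}

For unit jobs we use Theorem~\ref{thm:words} directly. A \emph{level} is a set
of pairwise incomparable jobs, and a \emph{level order} is a parallel
composition of series compositions of levels. These are special series-parallel
orders. For a fixed number of machines, unit jobs with a level order can be
scheduled optimally in polynomial time~\cite{DW85}.

\begin{theorem}
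\label{thm:unit}
There is a constant $c>0$ such that it is NP-hard to approximate the makespan
within $1+c$ for unit jobs with a level order.
\end{theorem}

\begin{proof}
Let $c$ and $(y,\mathcal S,n)$ be as in Theorem~\ref{thm:words}. Put
$r=|\mathcal S|$, $L=\lfloor(1+c)n\rfloor$, $B=rL+1$ and $m=rB^{q_0}+1$.
Replace each letter $a$ of $y$ by a level of $m-rB^a$ unit jobs, and each
letter $a$ of a word in $\mathcal S$ by a level of $B^a$ unit jobs. Compose the
levels of each word in series, and compose the words in parallel. The instance
has polynomial size because $q_0$ is a constant.

In the yes case, let $x$ be a word of length at most $n$ that hosts all of the
words. In step $i$, run the levels whose letters are mapped to position $i$ of
$x$. If $x[i]=a$, this takes at most $(m-rB^a)+rB^a=m$ machines. Thus
$\OPT\le n$.

Conversely, consider a schedule with integer start times and makespan at most
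$L$. Divide its steps into consecutive groups, one for each letter of $y$, so
that each level of $y$ runs within its own group. If a group is a single step,
label that step with the corresponding letter of $y$. Label all other steps
with $q_0$. The labels form an expansion $x$ of $y$ of length at most $L$. In a
step with label $a<q_0$, an entire level of $y$ runs, and only $rB^a$ machines
are left.

Consider a level of a word in $\mathcal S$, with letter $a$. Since
$B^a>L\cdot rB^{a-1}$, more than $rB^{a-1}$ of its jobs run in some one step.
The label of that step is at least $a$. Choosing such a step for every level
shows that $x$ weakly hosts every word in $\mathcal S$. In the no case,
therefore, $\OPT>(1+c)n$.
\end{proof}

\section{Open Problems}

The proof of Theorem~\ref{thm:main} depends on long jobs that cannot be
interrupted. For unit jobs with a series-parallel order, our results only place
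the best possible ratio between $1+c$ and~2, and they say nothing about
preemptive schedules. Both reductions also depend on the exact number of
machines. Is there a polynomial-time algorithm that schedules a series-parallel
order on $(1+\delta)m$ machines, for a small constant $\delta$, with makespan
at most $1+\delta$ times the optimum for $m$ machines? Finally, the depth to
which compositions are nested in Theorem~\ref{thm:main} grows as $\eps$
decreases. It would be interesting to know whether the ratio~2 can be improved
for level orders.

\begin{thebibliography}{CHLSW19}

\bibitem[BDM94]{BDM94}
P.~Bonizzoni, M.~Duella, and G.~Mauri.
Approximation complexity of longest common subsequence and shortest common
supersequence over fixed alphabet.
Technical report, Universit\`a degli Studi di Milano, 1994.

\bibitem[BK99]{BK99}
P.~Berman and M.~Karpinski.
On some tighter inapproximability results.
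In \emph{Proc. ICALP}, pages 200--209, 1999.

\bibitem[BK09]{BK09}
N.~Bansal and S.~Khot.
Optimal long code test with one free bit.
In \emph{Proc. FOCS}, pages 453--462, 2009.

\bibitem[BKN00]{BKN00}
R.~Bhatia, S.~Khuller, and J.~Naor.
The loading time scheduling problem.
\emph{J. Algorithms}, 36:1--33, 2000.

\bibitem[BN15]{BN15}
A.~Bazzi and A.~Norouzi-Fard.
Towards tight lower bounds for scheduling problems.
In \emph{Proc. ESA}, 2015. arXiv:1507.01906.

\bibitem[CHLSW19]{CHLSW19}
K.~Cheng, B.~Haeupler, X.~Li, A.~Shahrasbi, and K.~Wu.
Synchronization strings: Efficient and fast deterministic constructions over
small alphabets.
arXiv:1803.03530. Conference version in \emph{Proc. SODA}, 2019.

\bibitem[DLY91]{DLY91}
J.~Du, J.~Y.-T. Leung, and G.~H. Young.
Scheduling chain-structured tasks to minimize makespan and mean flow time.
\emph{Inform. and Comput.}, 92:219--236, 1991.

\bibitem[DS25]{DS25}
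R.~Das and H.~Sun.
Almost tight approximation hardness and online algorithms for resource
scheduling.
arXiv:2509.01086, 2025.

\bibitem[DW85]{DW85}
D.~Dolev and M.~K. Warmuth.
Profile scheduling of opposing forests and level orders.
\emph{SIAM J. Algebraic Discrete Methods}, 6:665--687, 1985.

\bibitem[FS02]{FS02}
U.~Feige and C.~Scheideler.
Improved bounds for acyclic job shop scheduling.
\emph{Combinatorica}, 22:361--399, 2002.

\bibitem[GJTY83]{GJTY83}
M.~R. Garey, D.~S. Johnson, R.~E. Tarjan, and M.~Yannakakis.
Scheduling opposing forests.
\emph{SIAM J. Algebraic Discrete Methods}, 4:72--93, 1983.

\bibitem[Gra66]{Gra66}
R.~L. Graham.
Bounds for certain multiprocessing anomalies.
\emph{Bell System Tech. J.}, 45:1563--1581, 1966.

\bibitem[HS21]{HS21}
B.~Haeupler and A.~Shahrasbi.
Synchronization strings: Codes for insertions and deletions approaching the
Singleton bound.
\emph{J. ACM}, 68(5), 2021.

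\bibitem[Hu61]{Hu61}
T.~C. Hu.
Parallel sequencing and assembly line problems.
\emph{Oper. Res.}, 9:841--848, 1961.

\bibitem[JL95]{JL95}
T.~Jiang and M.~Li.
On the approximation of shortest common supersequences and longest common
subsequences.
\emph{SIAM J. Comput.}, 24:1122--1139, 1995.

\bibitem[Law78]{Law78}
E.~L. Lawler.
Sequencing jobs to minimize total weighted completion time subject to
precedence constraints.
\emph{Ann. Discrete Math.}, 2:75--90, 1978.

\bibitem[LR78]{LR78}
J.~K. Lenstra and A.~H.~G. Rinnooy Kan.
Complexity of scheduling under precedence constraints.
\emph{Oper. Res.}, 26:22--35, 1978.

\bibitem[MS11]{MS11}
M.~Mastrolilli and O.~Svensson.
Hardness of approximating flow and job shop scheduling problems.
\emph{J. ACM}, 58(5), 2011.

\bibitem[PB18]{PB18}
D.~Prot and O.~Bellenguez-Morineau.
A survey on how the structure of precedence constraints may change the
complexity class of scheduling problems.
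\emph{J. Scheduling}, 21:3--16, 2018. arXiv:1510.04833.

\bibitem[Sve11]{Sve11}
O.~Svensson.
Hardness of precedence constrained scheduling on identical machines.
\emph{SIAM J. Comput.}, 40:1258--1274, 2011.

\bibitem[SW99]{SW99}
P.~Schuurman and G.~J. Woeginger.
Polynomial time approximation algorithms for machine scheduling: Ten open
problems.
\emph{J. Scheduling}, 2:203--213, 1999.

\end{thebibliography}
\end{document}
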